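# The crossover from Ising criticality to dipolar frustration in two-dimensional ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dipolar interaction breaks a perpendicularly magnetized film into domains, and yet the film obeys Ising scaling in a moderate field. Cannas and Vindigni explained this by postulating a scaling law in which the dipolar coupling $g$ is a third relevant field, with a new exponent $\omega$ that they estimated as $1/10$. Here we prove the scaling law for the square-lattice Ising model with the full $1/r^3$ interaction, and show that $\omega=1/6$. The crossover occupies a window of width $g^{4/3}$ in temperature and $g^{5/2}$ in field, centred on a shifted critical temperature. The crossover function has no spontaneous magnetization and reduces to the Ising equation of state for large arguments. Isotherms taken at the unshifted Onsager temperature collapse with a different exponent, exactly $1/8$, and therefore do not measure $\omega$.

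## I. Introduction

The scaling theory of the Curie point was built on short-ranged models. Real magnets also have dipolar interaction, and in a film magnetized out of plane an arbitrarily weak dipolar term removes the spontaneous magnetization [1]. Experiments nevertheless find two-dimensional Ising scaling once a small field is applied [2]. Cannas and Vindigni [3] reconciled these facts with a three-variable scaling hypothesis, supported by mean-field theory, an approximate renormalization group (RG) and simulations. The three methods gave $\omega=1/2$, $\omega\approx1$ and $\omega\approx1/10$.

Does the hypothesis hold, and with which exponent? Sak's power counting for long-range perturbations [4] assigns the RG eigenvalue $4-3-\frac14=\frac34$ to the $1/r^3$ tail, which suggests $\omega=1/6$. Power counting does not show that a scaling limit exists, and the usual correlation inequalities fail for a frustrated model.

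The closest rigorous results concern finite-range perturbations in zero field. Universality was proved for energy correlations in Ref. [5], and recently for critical spin correlations in Ref. [6], which builds an exact RG from conditional averages. Our RG rests on the same principle. Lemma 1 below is essentially a lemma of Ref. [6], and a version of Lemma 2 is obtained there by another method; we prove both. The new task is to follow an infinite-range, relevant perturbation, in a magnetic field, through the regime where it is no longer small.

Section II recalls the model and the known facts, and Section III states the scaling law. The proof consists of an RG construction (IV), a passage to the limit (V) and a bound in weak fields (VI). Section VII reinterprets the simulations of Ref. [3].

## II. Established facts and the model

The Hamiltonian is

$$\mathcal H=-J\sum_{\langle i,j\rangle}S_iS_j+g\sum_{\{i,j\}}\frac{S_iS_j}{|i-j|^3}-h\sum_iS_i, \tag{1}$$

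with $S_i=\pm1$ on $\mathbb Z^2$ and each pair counted once. We set $K=J/T$, $\lambda=g/T$, $H=h/T$ and $K_c=J/T_{c,0}=\frac12\ln(1+\sqrt2)$. Let $p(K,H,\lambda)$ be the thermodynamic limit of $\ln Z$ per site. Let $m$ be the magnetization of any translation-invariant Gibbs state.

With $u=g/J$ and $\tau$ the reduced temperature, the hypothesis of Ref. [3] reads

$$m=u^\omega\,G^\pm\!\left(\frac{|\tau|}{u^{8\omega}},\frac{h/J}{u^{15\omega}}\right). \tag{2}$$

It comes with two requirements: $G^\pm$ vanishes with the field, and Ising scaling is recovered when both arguments are large.

Below, $\langle\cdot\rangle$ is the critical nearest-neighbour average in the plane. The same average is written $\langle\cdot\rangle_N$ on a torus of side $N$, and $\langle\cdot\rangle_R^+$ in a disc of radius $R$ about the origin with plus boundary condition. $E_U$ is the critical conditional average over the spins in $U$. We write $B_R(i)=\{j:|j-i|_\infty<R\}$ and $B_R=B_R(0)$; a bar adds the boundary circuit $\partial B_R$. The norm $\|F\|$ is the supremum, and "even" means invariant under global spin reversal.

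Besides the Griffiths, FKG and GHS inequalities for the unfrustrated model, we use three published results.

* **(F1)** $\langle S_0S_r\rangle\sim C_\sigma|r|^{-1/4}$, and $\ell^{n/8}\langle S_{\ell\xi_1}\cdots S_{\ell\xi_n}\rangle$ converges as $\ell\to\infty$ for distinct $\xi_i$ [7]. Moreover $\|E_{B_R}S_0\|\le CR^{-1/8}$ [7,8].
* **(F2)** $\langle S_0S_{e_1}\rangle^+_R-\langle S_0S_{e_1}\rangle\sim1/(\pi R)$ [9]. If $R\to\infty$ and $|r|/R\to t\in(0,1)$, then $\langle S_0S_r\rangle_R^+/\langle S_0S_r\rangle\to(1+t)^{1/2}(1-t^2)^{-1/8}$ [7].
* **(F3)** $cH^{1/15}\le m(K_c,H,0)\le CH^{1/15}$ for $0<H\le1$ [10].

## III. The scaling law

Seen from far away, a pair of spins acts as a multiple of the energy density. The multiple is

$$q(r)=\lim_{R\to\infty}\frac{\langle S_0S_r\rangle^+_R-\langle S_0S_r\rangle}{\langle S_0S_{e_1}\rangle^+_R-\langle S_0S_{e_1}\rangle}. \tag{3}$$

Section IV shows that this limit exists and grows as $|r|^{3/4}$. It is nonnegative by Griffiths' inequality and equals 1 at the four neighbours of the origin. Hence

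$$A=\frac14\sum_{r\ne0}\frac{q(r)}{|r|^3} \tag{4}$$

is finite and $A\ge1$. For a large length $\ell$ we put

$$K=K_c+A\lambda+\frac x\ell,\qquad H=\frac y{\ell^{15/8}},\qquad\lambda=\frac z{\ell^{3/4}}, \tag{5}$$

$$\Phi_\ell(x,y,z)=\ell^2\,[\,p(K,H,\lambda)-p(K,0,\lambda)\,].$$

**Theorem.**

**(a)** As $\ell\to\infty$, $\Phi_\ell$ converges locally uniformly on $\mathbb R^3$ to a continuous function $\Phi$, even and convex in $y$. For all $s>0$,

$$\Phi(sx,s^{15/8}y,s^{3/4}z)=s^2\,\Phi(x,y,z). \tag{6}$$

**(b)** If the variables in (5) tend to $(x,y,z)$ as $\ell\to\infty$, then $\ell^{1/8}m\to M(x,y,z):=\partial_y\Phi(x,y,z)$ whenever this derivative exists. For each $(x,z)$ it exists except at countably many $y$ at most. For $z=0$ it exists at every $y\neq0$.

**(c)** For every $x$ and every $z>0$ there is a constant $C$ such that, for small $y\neq0$,

$$0\le\Phi(x,y,z)\le C\,|y|\,\bigl(\ln1/|y|\bigr)^{-1/20}. \tag{7}$$

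In contrast, $\Phi(x,y,0)\ge c\,x^{1/8}|y|$ for $x>0$.

Choosing $\ell=\lambda^{-4/3}$ gives the form (2), in the sense of part (b):

$$m\simeq\lambda^{1/6}\,M\!\left(\frac{K_c\,(T_{c,g}/T-1)}{\lambda^{4/3}},\ \frac H{\lambda^{5/2}},\ 1\right),\qquad T_{c,g}=T_{c,0}\,(1-Au). \tag{8}$$

Both requirements of Ref. [3] are met. By (7) and convexity, $M(x,y,1)\to0$ as $y\to0$. By (6), continuity and convexity, for $y\ne0$,

$$s^{-1/8}M(sx,s^{15/8}y,1)=M(x,y,s^{-3/4})\to M(x,y,0)\qquad(s\to\infty),$$

where either one-sided derivative may be used. The limit is the equation of state of the unfrustrated model.

No other exponent meets both requirements. The window of Eq. (2) is $\ell=\lambda^{-8\omega}$, for which $z=\lambda^{1-6\omega}$. If $\omega<1/6$, then $z\to0$ and the limit has a spontaneous magnetization. If $\omega>1/6$, the window $z=1$ would lie in the Ising regime, contrary to (c). Thus

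$$\omega=1/6 .$$

## IV. Real-space renormalization group

### A. Conditional averages

We need two properties of the critical model, proved in Appendices A and B.

**Lemma 1.** Let $X,Y$ be sets of sites at distance at least $d\geq1$, and let the boundary of $X$ be covered by $n$ squares of side $d$. In a finite subgraph of the lattice or torus, with couplings $K_c$ and arbitrary fields, let $Z(\alpha,\beta)$ be the partition function with spins $\alpha$ on $X$ and $\beta$ on $Y$. Then

$$Z(\alpha,\beta)Z(\alpha',\beta')\le e^{Cn}Z(\alpha,\beta')Z(\alpha',\beta).$$

In particular, if $F\ge0$ depends on the spins in $X$ and $U$ is the $d$-neighbourhood of $X$, any two values of $E_UF$ agree up to a factor $e^{Cn}$.

**Lemma 2.** Let $\mathcal E_R=E_{B_R}[S_0S_{e_1}]-\langle S_0S_{e_1}\rangle$. Then $\|\mathcal E_R\|\le C/R$. For each even function $F$ of the spins in $\bar B_r$, $r\geq1$, there is a number $q_F$ with $|q_F|\le Cr\|F\|$ such that

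$$E_{B_R}F=\langle F\rangle+q_F\,\mathcal E_R+O\bigl(r^2R^{-2}\|F\|\bigr)$$

for all $R\ge r$, uniformly in the boundary spins.

To treat $S_0S_r$ with large $|r|$, first average each spin over a square of radius $|r|/8$. By (F1) the result has norm $O(|r|^{-1/4})$. Lemma 2 then gives, for $|r|\le R/2$,

$$E_{B_R}[S_0S_r]=\langle S_0S_r\rangle+q(r)\,\mathcal E_R+O\bigl(|r|^{7/4}R^{-2}\bigr),\qquad|q(r)|\le C|r|^{3/4}. \tag{9}$$

Average (9) in a plus disc of radius $2R$ and use (F2). Letting $R\to\infty$ identifies $q(r)$ with (3). Letting instead $|r|\to\infty$ at fixed $t=|r|/2R$, and then $t\to0$, gives

$$q(r)\sim\frac\pi2\,C_\sigma|r|^{3/4}. \tag{10}$$

### B. One RG step

We work on a torus whose side $N$ is a multiple of all block sizes, and always let $N\to\infty$ first. An *interaction* is a list $W=\sum_XW_X$ of even functions, each assigned a set $X$ containing the spins on which it depends. A set may occur more than once. Let $|X|_R$ be the number of $R\times R$ blocks that meet $X$. For a parameter $w\ge3$ define

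$$\psi(d)=\min(d,\ell)+\frac{\min(d,w\ell)}{\ln w},$$

$$\|W\|_{R,\kappa}=\max_{\text{block }\square}\ \sum_{X\cap\square\neq\emptyset}e^{\kappa|X|_R}\Bigl(1+\frac{\psi(\operatorname{diam}X)}R\Bigr)\|W_X\| .$$

The function $\psi$ is increasing and subadditive, and $\psi(d)\le2d$. The parameter $w$ is needed only in Section VI, and no constant in this section depends on it.

**Lemma 3.** Let $0<\theta\le\kappa\le1$ and $\|W\|_{R,\kappa}\le\varepsilon\le c\theta$. Attach to each term a set $U_X$ that is a union of at most two squares of radius at most $R$, centred in $X$. There is an interaction $\mathcal Q$, analytic in $W$ and real for real $W$, with

$$\|\mathcal Q\|_{R,\kappa-\theta}\le C\varepsilon^2/\theta,$$

such that $W'=\sum_XE_{U_X}W_X+\mathcal Q$ has the following property for real $W$. If $f_i$ are real functions of the spins in $\bar B_R(i)$, with $\|f_i\|\le\phi\le\varepsilon R^{-2}$, and $f_i'=E_{B_{R/8}(i)}f_i$, then

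$$\Bigl|\ln\langle e^{W+\sum f_i}\rangle_N-\ln\langle e^{W'+\sum f'_i}\rangle_N\Bigr|\le C\varepsilon\phi N^2. \tag{11}$$

The proof is in Appendix C. In zero field ($\phi=0$) the step is exact.

### C. Iteration

Take a pair perturbation $W[v]=\frac12\sum_{i,r}v(r)S_iS_{i+r}$ with $v(r)=v(-r)$, restricted on the torus to $0<|r|_\infty<N/2$. We measure its strength at scale $R$ by

$$a_R(v)=R\,\Bigl|\sum_{|r|\le R/2}v(r)q(r)\Bigr|+\sum_{|r|\le R/2}|v(r)|\,|r|^{7/4}+R^{3/4}\!\sum_{|r|>R/2}|v(r)|\,\psi(|r|),$$

$$\|v\|_*=\sup_{1\le R\le\ell}(\ell/R)^{2/3}a_R(v).$$

The model (1) with parameters (5) corresponds to

$$v(r)=(A\lambda+x/\ell)\,\mathbf 1_{|r|=1}-\lambda|r|^{-3}. \tag{12}$$

The choice (4) cancels its leading thermal component. For $R\ge2$,

$$\sum_{|r|\le R/2}v(r)q(r)=\frac{4x}\ell+\lambda\sum_{|r|>R/2}\frac{q(r)}{|r|^3}=\frac{4x}{\ell}+O(\lambda R^{-1/4}). \tag{13}$$

It follows that $a_R(v)\le C|x|R/\ell+C|z|(R/\ell)^{3/4}[1+\ln(\ell/R)]$, and so

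$$\|v\|_*\le C(|x|+|z|). \tag{14}$$

Let $R_k=L^k$, where $L$ is a large multiple of 8. Define renormalized spins by $s^0_i=S_i$ and $s_i^k=E_{B_{R_k/8}(i)}S_i$, so that $\|s_i^k\|\le CR_k^{-1/8}$. The first-order renormalized interaction is

$$P_k=\frac12\sum_iE_{B_{R_k}(i)}\!\!\sum_{|r|\le R_k/2}\!\!v(r)\bigl(S_iS_{i+r}-\langle S_0S_r\rangle\bigr)+\frac12\sum_i\sum_{|r|>R_k/2}v(r)\,s_i^ks^k_{i+r}.$$

It has one *near* term for each $i$ and one *far* term for each $(i,r)$. Each term is assigned the closed squares over which it was averaged (the two sites, if $k=0$).

A block is met by $O(R_k^2)$ near terms, and by the far terms with an endpoint among $O(R_k^2)$ sites. Equation (9) and (F1) therefore give $\|P_k\|_{R_k,1}\le C_0\,a_{R_k}(v)$.

**Proposition.** Given $D\geq1$, there are $\rho_0$ and $C$, independent of $\ell,w,N$, with the following property. If $\|v\|_*\le D$, $|y|\le D$ and $\rho=R_n/\ell\le\rho_0$, there is an interaction $Q_n$, analytic in $v$, with

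$$\|Q_n\|_{R_n,0}\le C\rho^{10/9}, \tag{15}$$

such that for real $v$ the interaction $W_n=P_n+Q_n$ satisfies

$$\ln\frac{\langle e^{W[v]+H\sum S_i}\rangle_N}{\langle e^{W[v]}\rangle_N}=\ln\frac{\langle e^{W_n+H\sum s^n_i}\rangle_N}{\langle e^{W_n}\rangle_N}+O\Bigl(\rho^{13/24}\,|y|\,\frac{N^2}{\ell^2}\Bigr). \tag{16}$$

*Proof.* Put $\varepsilon_k=C_0D(R_k/\ell)^{2/3}$, $\theta_k=\varepsilon_k^{1/4}$, $\kappa_0=1$ and $\kappa_{k+1}=\kappa_k-\theta_k$. For small $\rho_0$, $\kappa_k\geq1/2$ for all $k\le n$. Starting from $Q_0=0$, we show inductively that $\|Q_k\|_{R_k,\kappa_k}\le\varepsilon_k^{5/3}$.

Write $R=R_k$ and $R'=LR$. Since $\|P_k+Q_k\|_{R',\kappa_k}\le2L^2\varepsilon_k$, Lemma 3 applies at scale $R'$. We choose the averaging sets as follows.

* *Terms of $P_k$.* For near terms, and for far terms with $|r|\le R'/2$, take $B_{R'}(i)$. For the other far terms take $B_{R'/8}(i)\cup B_{R'/8}(i+r)$. These sets contain the previous ones, so the averaged terms add up to $P_{k+1}$ plus a constant.
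* *Terms of $Q_k$ with $\operatorname{diam}X\le R'$.* Take $B_{R'}(i)$ for a fixed $i\in X$, and discard the constant $\langle Q_{k,X}\rangle$. By Lemma 2 the norm of the term is multiplied by at most $CL^{-1}(1+\operatorname{diam}X/R)$. Its new weight is bounded.
* *Other terms of $Q_k$.* Take the empty set. Here $\psi(\operatorname{diam}X)\ge R'$, so the weight is multiplied by at most $2/L$.

Each new block receives terms from $O(L^2)$ old blocks. Let $Q_{k+1}$ consist of the averaged terms of $Q_k$ together with $\mathcal Q$. Then

$$\|Q_{k+1}\|_{R',\kappa_{k+1}}\le C_1L\,\varepsilon_k^{5/3}+CL^4\varepsilon_k^{7/4},$$

with $C_1$ independent of $L$. Now $\varepsilon_{k+1}^{5/3}=L^{10/9}\varepsilon_k^{5/3}$. The induction closes if we first choose $L$ with $2C_1\le L^{1/9}$, and then $\rho_0$ small. This proves (15).

The discarded constants do not depend on $H$ and cancel in (16). At step $k$ we use (11) with $f_i=Hs_i^k$ and $\phi=C|H|R_k^{-1/8}$, which is admissible for small $\rho_0$. The errors add up to $C|H|N^2\sum_{k<n}\varepsilon_kR_k^{-1/8}$, which is the error in (16). ∎

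Let $\Psi_\ell(v,y)$ be the limit as $N\to\infty$ of $\ell^2N^{-2}$ times the left side of (16). For the potential (12) it equals $\Phi_\ell$.

Since $P_n$ is linear in $v$ and $Q_n$ is bounded and analytic, Cauchy's estimate on the ball of radius $2D$ gives $\|W_n(v)-W_n(v')\|_{R_n,0}\le C\|v-v'\|_*$. There are $(N/R_n)^2$ blocks. Hence, for $\|v\|_*,\|v'\|_*,|y|\le D$ and any $\rho\in[1/\ell,\rho_0]$,

$$|\Psi_\ell(v,y)-\Psi_\ell(v',y)|\le C\rho^{13/24}+C\rho^{-2}\|v-v'\|_* . \tag{17}$$

Equation (16) with $\rho$ of order $\rho_0$ also gives $|\Psi_\ell|\le C$.

## V. Existence of the scaling limit

Fix $(x,y,z)$ and take $w=3$. We use (17) to trade the dipolar potential for one with no structure at the lattice scale. For small $\eta>0$ define

$$\tilde v(r)=\begin{cases}j_\ell\,\ell^{-15/4},&0<|r|\le\eta\ell,\\ -\lambda|r|^{-3},&\eta\ell<|r|\le\ell/\eta,\\0,&|r|>\ell/\eta,\end{cases}$$

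where $j_\ell$ is fixed by $\sum_{|r|\le\eta\ell}(\tilde v-v)\,q=0$. By (10) and (13), $j_\ell$ converges as $\ell\to\infty$, and its limit is $O(\eta^{-3})$.

Consider the part of $v-\tilde v$ with $|r|\le\eta\ell$. For $R\ge2\eta\ell$ only the middle term of $a_R$ survives, and it is $O(\eta^{3/4})$. For smaller $R$ we have $a_R\le C(R/\ell)^{3/4}[1+\ln(2\eta\ell/R)]$. The part with $|r|>\ell/\eta$ has norm $O(\eta)$. Thus, for large $\ell$,

$$\|v-\tilde v\|_*\le C\eta^{1/12}. \tag{18}$$

We now show that $\Psi_\ell(\tilde v,y)$ converges at fixed $\eta$. The method is the usual reduction to a finite window; compare Ref. [11] for ferromagnetically coupled planes.

*Stability.* Let $d=\lceil\ell/\eta\rceil$. Suppose that $V=\sum u_{ij}S_iS_j+\sum h_iS_i$ lives on $n$ blocks of side $d$, with $|u_{ij}|\le a\,d^{-15/4}\mathbf 1_{|i-j|\le d}$ and $|h_i|\le a\,d^{-15/8}$. We claim that, in the plane or on the torus,

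$$\ln\langle e^V\rangle\le C(a)\,n. \tag{19}$$

For a block put $\varphi=d^{-15/8}\sum_{i\in\square}S_i$. Griffiths' inequality and (F3) give $\ln\langle e^{t\varphi}\rangle\le C|t|^{16/15}$. Integrating over a Gaussian $t$ shows that $\langle e^{a\varphi^2}\rangle$ is bounded uniformly in $d$, for every $a$.

All spin correlations are nonnegative, so expanding the exponential gives $\langle e^V\rangle\le\langle\exp\sum_\square(9a\varphi_\square^2+a\varphi_\square)\rangle$. Hölder's inequality separates the four sublattices of blocks, and Lemma 1 decouples the blocks within each. This proves (19).

*Reduction to a window.* Divide the torus into square cores of side $\Lambda d$, separated by corridors of width $d$. Write $W[\tilde v]+H\sum S_i=V_0+V_1$, where $V_0$ contains the terms inside cores. Then $V_1$ lives on a fraction $O(1/\Lambda)$ of the blocks.

Let $\mathcal P(V)=\ln\langle e^V\rangle_N$. For $0<t<1$, convexity, the Cauchy–Schwarz inequality and (19) give

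$$\begin{aligned}|\mathcal P(V_0+V_1)-\mathcal P(V_0)|&\le t\max_\pm\bigl[\mathcal P(V_0\pm V_1/t)-\mathcal P(V_0)\bigr]\\&\le t\bigl[\tfrac12\mathcal P(2V_0)+\mathcal P(-V_0)+\tfrac12\max_\pm\mathcal P(\pm2V_1/t)\bigr]\\&\le\bigl(Ct+C(t)/\Lambda\bigr)N^2/d^2 .\end{aligned}$$

By Lemma 1, $\mathcal P(V_0)$ equals $\ln\langle e^{V_{\rm core}}\rangle+O(\Lambda)$ per core, where $V_{\rm core}$ is the interaction in one core. All errors per block become small, uniformly in $\ell$, if we take first $t$ small and then $\Lambda$ large.

*Convergence in a window.* Each moment $\langle V_{\rm core}^k\rangle$ is a Riemann sum of rescaled spin correlations against bounded kernels that converge almost everywhere. The correlations converge by (F1). By the Gaussian inequality [12] they are dominated by sums over pairings of products of $C|\xi_i-\xi_j|^{-1/4}$, which are integrable. So each moment converges.

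Let $\bar V$ be $V_{\rm core}$ with its coefficients replaced by their moduli. Then $|\langle V_{\rm core}^k\rangle|/k!\le2^{-k}\langle e^{2\bar V}\rangle$. By (19), $\langle e^{V_{\rm core}}\rangle$ converges. The limit is positive because $\langle e^{V}\rangle\ge1/\langle e^{-V}\rangle$. Applying all this with and without the field proves that $\Psi_\ell(\tilde v,y)$ converges.

*Proof of (a) and (b).* By (17) and (18), the upper and lower limits of $\Phi_\ell$ differ by at most $C\rho^{13/24}+C\rho^{-2}\eta^{1/12}$. Letting $\eta\to0$ and then $\rho\to0$ proves pointwise convergence.

The potential (12) is linear in $(x,z)$, so (14) and (17) give equicontinuity in these variables as $\ell\to\infty$. Convexity and boundedness give it in $y$. Hence the convergence is locally uniform and $\Phi$ is continuous. Equation (6) is the limit of the identity $\Phi_\ell(sx,s^{15/8}y,s^{3/4}z)=s^2\Phi_{\ell/s}(x,y,z)$.

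The number $\ell^{1/8}m$ lies between the one-sided $y$-derivatives of the convex function $\Phi_\ell$. Its limit points therefore lie between those of $\Phi$, which differ at countably many $y$ at most. For $z=0$ the magnetization is concave in $y>0$ by the GHS inequality, so its limit is continuous there. ∎

## VI. Loss of the spontaneous magnetization

The lower bound at $z=0$ in (c) follows from convexity and Yang's formula, $m\asymp(K-K_c)^{1/8}$ in zero field [13]. For $z>0$ we adapt the spin-reversal argument of Biskup, Chayes and Kivelson [1]. To make it uniform in $\ell$, we apply it to the renormalized model.

Let $y>0$ be small and $w=1/y$. Write $R=R_n$, $s_i=s_i^n$ and $V=W_n+H\sum s_i$. Let $\nu(\cdot)=\langle\,\cdot\,e^V\rangle_N/\langle e^V\rangle_N$ and $\bar m=N^{-2}\sum_i\nu(s_i)$. By (16) and convexity in $H$,

$$\Phi_\ell\le y\,\ell^{1/8}\limsup_{N\to\infty}\bar m+Cy\rho^{13/24}. \tag{20}$$

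Let $\Theta$ reverse the spins in a square $\Sigma$ of side $\lceil w\ell\rceil$, and surround $\Sigma$ by a corridor of width $R$. The terms of $V$ that meet the corridor have total norm $O(w/\rho)$. By Lemma 1 and spin-reversal symmetry, $\Theta$ changes the critical distribution of the spins off the corridor by a factor at most $e^{Cw/\rho}$. Therefore $\langle e^{V\circ\Theta}\rangle_N\le e^{Cw/\rho}\langle e^V\rangle_N$, and Jensen's inequality gives

$$\nu(V\circ\Theta-V)\le Cw/\rho. \tag{21}$$

We average (21) over all positions of $\Sigma$ and examine the three parts of $V$.

*The field* contributes at most $CH(w\ell)^2R^{-1/8}=Cw\rho^{-1/8}$ in modulus.

*The remainder $Q_n$* has even terms, so a term changes only if $\Sigma$ splits its set $X$. The number of such positions is at most

$$C|X|_R\,w\ell\,\min(\operatorname{diam}X,w\ell)\le C|X|_R\,w\ell\,\psi(\operatorname{diam}X)\ln w .$$

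Summing the definition of the norm over all blocks gives

$$\sum_X|X|_R\,\psi(\operatorname{diam}X)\|Q_{n,X}\|\le N^2R^{-1}\|Q_n\|_{R,0}.$$

By (15), the averaged contribution is $O(\rho^{1/9}w\ln w)$.

*The first-order part $P_n$* changes by $O(w/\rho)$ through the terms with a centre within $2R$ of $\partial\Sigma$. Among the other terms, only far pairs with exactly one end in $\Sigma$ change, and they change sign. The averaged contribution is thus

$$2\lambda\sum_rk(r)\,\mathcal C(r)+O(w/\rho),\qquad k(r)=\frac{n(r)}{|r|^3}\mathbf 1_{|r|>R/2}.$$

Here $\mathcal C(r)=N^{-2}\sum_i\nu(s_is_{i+r})$, and $n(r)$ counts the $i\in\Sigma$ with $i+r\notin\Sigma$.

We have $n(r)\le Cw\ell|r|$, with a matching lower bound for $|r|\le w\ell$, and $n$ changes by $O(w\ell)$ between neighbouring $r$. In particular $\hat k(0)=\sum_rk(r)\ge c\,w\ell\ln w$.

For a wave vector $\mathbf p\ne0$, the terms of $\hat k(\mathbf p)=\sum_r k(r)\cos(\mathbf p\cdot r)$ with $|r|\le1/|\mathbf p|$ are nonnegative. The rest of $k$ has total variation $O(w\ell|\mathbf p|)$. One summation by parts, along the larger component of $\mathbf p$, gives $\hat k(\mathbf p)\ge-Cw\ell$.

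The Fourier coefficients of $\mathcal C$ are nonnegative. They sum to $\mathcal C(0)\le CR^{-1/4}$, and the one at $\mathbf p=0$ is at least $\bar m^2$. Hence

$$\lambda\sum_rk(r)\,\mathcal C(r)\ge c\,z\,\ell^{1/4}\bar m^2\,w\ln w-Cw\rho^{-1/4}.$$

Inserting the three contributions in (21), we obtain

$$z\,\ell^{1/4}\bar m^2\le\frac C{\rho\ln w}+C\rho^{1/9}.$$

For small $y$ and large $\ell$ we may choose $\rho$ within a factor $L$ of $(\ln w)^{-9/10}$. Then $\ell^{1/8}\bar m\le C(\ln w)^{-1/20}$, and (20) gives (7). This completes the proof of the theorem. ∎

## VII. Comparison with Monte-Carlo results

The estimate $\omega\approx1/10$ of Ref. [3] came from collapsing isotherms simulated at the Onsager temperature $T_{c,0}$. That temperature differs from $T_{c,g}$ by an amount of order $u$, which is asymptotically much larger than the crossover width $u^{4/3}$.

The theorem says what such isotherms measure. Put $K=K_c$ and $\ell=1/\lambda$ in (5). Then $x=-A$ and $z=\lambda^{1/4}\to0$, so for every $y\neq0$

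$$\lambda^{-1/8}\,m\bigl(K_c,\,y\lambda^{15/8},\,\lambda\bigr)\longrightarrow M(-A,y,0). \tag{22}$$

As $u\to0$ the isotherms collapse with exponent exactly $1/8$, onto an ordinary Ising isotherm above the critical temperature. The fitted value $0.1$ should be compared with this exponent. To measure $\omega$, one has to follow the line $T=T_{c,g}$.

A rough value of the shift, not a rigorous one, follows from using (10) for all $|r|>1$ with $C_\sigma\approx0.703$. This gives $A\approx7.6$, or $T_{c,g}\approx T_{c,0}-17g$. The part of the series (4) beyond a radius $r_0$ is about $7r_0^{-1/4}$. With such slow convergence, a smaller effective slope at the couplings accessible to simulation, like the value $11.3$ quoted in Ref. [3], is not surprising.

## VIII. Discussion

The scaling hypothesis of Cannas and Vindigni holds for the Hamiltonian (1), with $\omega=1/6$ and with the temperature measured from $T_{c,g}$. The dipolar interaction acts in two ways. Its short-distance part shifts the critical temperature by an amount of order $g$. Its tail becomes important at the length $(J/g)^{4/3}$, where it removes the jump of the magnetization. Ising scaling about $T_{c,g}$ survives in fields $h/J\gg(g/J)^{5/2}$, which is consistent with the small fields that restore it in experiments [2].

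Several questions remain open. We have no closed form for $\Phi$, and the logarithmic bound (7) is presumably far from optimal. For $z\neq0$ we have not excluded jumps of $M$ at countably many nonzero fields. The proof does not identify the stripe or bubble phases that $\Phi(x,y,1)$ should describe. Finally, Lemma 2 uses free fermions, so three-dimensional magnets need a different input.

## Appendix A: Proof of Lemma 1

Summing out spins preserves the FKG lattice condition. Hence

$$\Gamma(\alpha,\beta)=\ln\frac{Z(\alpha,\beta)Z(-,-)}{Z(\alpha,-)Z(-,\beta)}$$

is increasing in $\alpha$ and $\beta$, and $0\le\Gamma\le\Gamma(+,+)$. The logarithm of any cross ratio is then at most $2\Gamma(+,+)$.

Merge $X$ into one spin and $Y$ into another. Their effective coupling is $\Gamma(+,+)/4$. After we add fields that cancel their effective fields, their covariance is $\tanh[\Gamma(+,+)/4]$.

Ding, Song and Sun [14, Corollary 1.3] proved that in any finite ferromagnet the covariance of two spins in arbitrary fields is at most their correlation in zero field. The latter is the probability that $X$ and $Y$ are connected in the Fortuin–Kasteleyn representation.

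Cover the sites at distance $\lfloor d/2\rfloor$ from $X$ by $O(n)$ squares of side $d/10$. Each is surrounded by a dual circuit within the concentric square of side $d/5$, with probability at least $c$ for any boundary condition [8]. These circuits together disconnect $X$ from $Y$. For bounded $d$, we close the $O(n)$ bonds leaving $X$ instead. The FKG inequality gives $\tanh[\Gamma(+,+)/4]\le1-e^{-Cn}$, and so $\Gamma(+,+)\le C'n$. ∎

## Appendix B: Proof of Lemma 2

We may assume that $r$ and $R/r$ exceed large constants. The other cases follow by enlarging $r$ and $C$.

**Fermions.** Take an $N\times N$ cylinder centred at the origin, periodic vertically, with $N\gg R$ and arbitrary nonzero real couplings. Let the transfer matrix $T_n$ contain the bonds between rows $n$ and $n+1$, and half of each coupling within these rows. The Majorana operators

$$\gamma_{j,1}=\Bigl(\prod_{k<j}\sigma^x_k\Bigr)\sigma_j^z,\qquad\gamma_{j,2}=\Bigl(\prod_{k<j}\sigma^x_k\Bigr)\sigma_j^y$$

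satisfy $\sigma_j^x=i\gamma_{j,1}\gamma_{j,2}$ and $\sigma^z_j\sigma^z_{j+1}=i\gamma_{j,2}\gamma_{j+1,1}$. Thus $T_n^{-1}\gamma T_n=\mathsf M_n\gamma$, where $\mathsf M_n$ is banded and depends locally on the couplings. Up to a product of single-bond factors, $Z^2=\det(1+\mathsf M_{N-1}\cdots\mathsf M_0)$ [15].

This determinant equals $\det\mathcal K$, where $(\mathcal Kf)_{n+1}=f_{n+1}-\mathsf M_nf_n$ with antiperiodic boundary condition. The anticommutation relations give

$$\mathcal K^{-1}(u,u')=\tfrac12\langle\mathrm T\,\gamma_u\gamma_{u'}\rangle .$$

Here $u$ denotes a site and a component, and $\mathrm T$ is fermionic row ordering, with $\gamma_u$ on the left in equal rows. The matrix $\mathcal K^{-1}-\frac12$ is antisymmetric.

For critical couplings, the Fourier symbol of $\mathsf M$ is conjugate to

$$\begin{pmatrix}\sqrt2&i\\-i&\sqrt2\end{pmatrix}\begin{pmatrix}\sqrt2&-ie^{-ik}\\ ie^{ik}&\sqrt2\end{pmatrix},$$

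which has determinant 1 and trace $4-2\cos k$. By the Cayley–Hamilton theorem, each component of a local solution of $\mathcal Kf=0$ is discrete harmonic wherever the couplings are critical.

From now on $\mathcal K$ and $G=\mathcal K^{-1}$ refer to critical couplings, and averages are taken on the cylinder. Let $F_a=\exp\sum\delta K_{ij}S_iS_j$, where the sum runs over the bonds of $\partial B_R$ for $a=1$ and over those of $\bar B_r$ for $a=2$. Inserting $F_a$ changes $\mathcal K$ to $\mathcal K+\Delta_a$, with inverse $G_a$.

**A uniform bound.** We claim that, for any $\delta K$ (including zero),

$$|G_a(u,u')|\le C/d \tag{B1}$$

in the following two cases:

* $a=1$, $u\in\partial B_{R/4}$, $u'\in\partial B_{R/2}$ and $d=R/100$;
* $a=2$, $u$ and $u'$ within a bounded distance of $\partial B_{2r}$ and $\partial B_{4r}$ respectively, and $d=r/100$.

Let $I$ be a horizontal segment of length $d$ centred within $d$ of $u$. For real $f$, put $\gamma(f)=\sum_{j\in I}f_j\gamma_{j,\tau}$. This operator reverses all spins to the left of $I$ (its *string*) and acts on $I$ by a matrix $O$ of norm $\|f\|_2$. Define $\gamma(f')$ near $u'$ in the same way.

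In the sum over configurations, the row of an insertion is doubled. Take the square of side $2d$ centred on $I$. Fix all spins except those on the two copies of $I$ and those inside the upper and lower half squares. The remaining sum is $Z_+^{\mathsf T}OZ_-$, where $Z_\pm$ are the half-square partition functions, regarded as vectors indexed by the spins on $I$.

Each $Z_\pm$ depends on the spins $\zeta$ on the rest of its base, and on the spins $\beta$ on its other three sides. If the other string crosses the half square, we remove it by reversing the spins beyond it, which only changes $\beta$.

Apply Lemma 1 with $\zeta$ treated as fields. It shows that $Z_\pm/\|Z_\pm\|_2$ agrees entrywise, up to a bounded factor, with a positive unit vector $\chi_\pm(\zeta)$ that does not depend on $\beta$. Hence

$$|Z_+^{\mathsf T}OZ_-|\le\|f\|_2\|Z_+\|_2\|Z_-\|_2\le C\|f\|_2\;Z_+^{\mathsf T}\chi_+\chi_-^{\mathsf T}Z_- .$$

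The two squares are disjoint, so we can use this bound at both insertions. It replaces $\gamma(f)$ by $C\|f\|_2\Pi$, where $\Pi$ has the same string and has $\chi_+\chi_-^{\mathsf T}$ in place of $O$. The operator $\Pi$ has nonnegative entries and norm one.

All weights are now nonnegative. Fix the spins outside the $d$-neighbourhood of the modified bonds. For $a=2$, each string misses this neighbourhood or cuts it in two. For $a=1$, both strings cross the annulus. In either case a spin reversal removes the strings from the neighbourhood. By Lemma 1, deleting $F_a$ then costs a factor at most $C\langle F_a\rangle$.

The modified partition function is $\langle F_a\rangle\operatorname{Tr}T^N$, where $T$ is the critical transfer matrix. If the insertions are $n$ rows apart, it follows that

$$|\langle\gamma(f)\gamma(f')\rangle_a|\le C\|f\|_2\|f'\|_2\,\frac{\operatorname{Tr}(T^{N-n}\,\Pi\,T^n\,\Pi')}{\operatorname{Tr}T^N}\le C\|f\|_2\|f'\|_2 .$$

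The last step is Hölder's inequality for traces, since $T$ is positive definite.

A discrete harmonic function at $u$ is an average of its values in a square of side $d/2$ about $u$, with weights at most $C/d^2$. These weights form $O(d)$ rows, each of $\ell^2$ norm $O(d^{-3/2})$. Averaging in both $u$ and $u'$ gives (B1).

**The determinant.** Put $t_a=\Delta_a-\Delta_aG_a\Delta_a$, which is supported near the modified bonds. The matrix $D_a=G-G_a=Gt_aG$ is antisymmetric. The ratio $\varrho=\langle F_1F_2\rangle/(\langle F_1\rangle\langle F_2\rangle)$ satisfies

$$\varrho^2=\frac{\det(1+G\Delta_1+G\Delta_2)}{\det(1+G\Delta_1)\det(1+G\Delta_2)}=\det(1-Gt_1Gt_2).$$

Let $\mathcal J=[\mathcal K,\mathbf 1_{B_{2r}}]$ and $\mathcal J'=[\mathcal K,\mathbf 1_{B_{4r}}]$. Since $G\mathcal JG=[\mathbf 1_{B_{2r}},G]$, we have $t_1G\mathcal JGt_2=-t_1Gt_2$. Similarly $t_2G\mathcal J'Gt_1=t_2Gt_1$. Therefore

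$$\varrho^2=\det(1+D_1\mathcal JD_2\mathcal J'). \tag{B2}$$

By (B1), $\mathcal JD_2\mathcal J'$ has $O(r)$ nonzero rows and columns, with entries $O(1/r)$.

The matrix $D_1$ is harmonic in each variable in $B_{3R/4}$. By (B1) and the maximum principle it is $O(1/R)$ on $B_{R/4}\times B_{R/4}$. Its discrete gradients on $B_{R/8}\times B_{R/8}$ are then $O(1/R^2)$.

The change of $\langle S_0S_{e_1}\rangle$ caused by $F_1$ is

$$\mathcal E=-2i\,D_1\bigl((0,2),(e_1,1)\bigr)=O(1/R).$$

At coinciding sites $D_1$ is an antisymmetric $2\times2$ matrix, so it has a single independent entry. Hence, throughout $B_{5r}\times B_{5r}$,

$$D_1=\frac{i\mathcal E}2\begin{pmatrix}0&-1\\1&0\end{pmatrix}+O(r/R^2).$$

The trace of the $k$-th power of $D_1\mathcal JD_2\mathcal J'$ is at most $(Cr/R)^k$ in modulus. Expanding (B2) and taking real parts gives

$$\varrho=1+b\,\mathcal E+O(r^2/R^2),\qquad|b|\le Cr,$$

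where $b$ depends neither on $F_1$ nor on $R$.

Finally take $\delta K_{ij}=t\,\xi_i\xi_j$ on $\partial B_R$ and $\delta K_{ij}=t\,\alpha_i\alpha_j$ in $\bar B_r$. Let $t\to\infty$ and then $N\to\infty$, along subsequences on which $b$ converges for every $\alpha$. The critical Gibbs state is unique, so

$$\frac{\operatorname{Prob}(\pm\alpha\mid\xi)}{\operatorname{Prob}(\pm\alpha)}=1+b(\alpha)\,\mathcal E_R(\xi)+O(r^2/R^2).$$

Multiplying by $F(\alpha)\operatorname{Prob}(\alpha)$ and summing proves the lemma, with $q_F=\langle bF\rangle$. ∎

## Appendix C: Implementation of the RG step

We prove Lemma 3. Let $\tilde E_U$ be the average over a configuration $\tilde S$ obtained from $S$ by resampling the spins in $U$ from their critical conditional law. Write $\Delta V=V(\tilde S)-V(S)$. For any functions $V$ and $F$,

$$\langle e^VF\rangle_N=\bigl\langle e^V\,\tilde E_U[F(\tilde S)\,e^{\Delta V}]\bigr\rangle_N, \tag{C1}$$

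since the right side is $\langle E_U[Fe^V]\rangle_N$. For $0\le t\le1$ we look for a solution of

$$W_t=(1-t)W+t\sum_XE_{U_X}W_X+\int_0^t\Gamma_{t'}\,dt',\qquad\Gamma_t=\sum_X\tilde E_{U_X}\bigl[W_X(\tilde S)\,(e^{\Delta W_t}-1)\bigr]. \tag{C2}$$

A solution has $\dot W_t=\sum_X\bigl(\tilde E_{U_X}[W_X(\tilde S)e^{\Delta W_t}]-W_X\bigr)$. By (C1), $\langle e^{W_t}\rangle_N$ is then constant. We set $\mathcal Q=\int_0^1\Gamma_t\,dt$.

**Solving (C2).** We use weights that decrease in time, as in Cauchy–Kovalevskaya arguments:

$$\mu_t(X)=e^{(\kappa-\theta t)|X|_R}\Bigl(1+\frac{\psi(\operatorname{diam}X)}R\Bigr),\qquad\mathcal N(\Gamma)=\max_\square\sum_{X\cap\square\ne\emptyset}\int_0^1\mu_t(X)\|\Gamma_{t,X}\|\,dt .$$

Enlarging $X$ to $X'=X\cup\bar U_X$ multiplies its weight by at most a constant. Also, $\int_{t'}^1|X|_R\,\mu_t(X)\,dt\le\mu_{t'}(X)/\theta$. Thus, if $\mathcal N(\Gamma)\le\varepsilon$, the first equation of (C2) gives

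$$\|W_t\|_{R,\kappa-\theta t}\le C\varepsilon,\qquad\max_\square\sum_{Y\cap\square\ne\emptyset}\int_0^1|Y|_R\,\mu_t(Y)\|W_{t,Y}\|\,dt\le\frac{C\varepsilon}\theta . \tag{C3}$$

Expand the exponential in the second equation of (C2). A term of order $n\geq1$ is labelled by $X$ and by sets $Y_1,\dots,Y_n$ that meet $U_X$. It is even, and its norm is at most $\|W_X\|\,2^n\prod_i\|W_{t,Y_i}\|/n!$. We assign it the set $X'\cup Y_1\cup\dots\cup Y_n$. By subadditivity of $\psi$, this set has weight at most $\mu_t(X')\prod_i\mu_t(Y_i)$.

We now sum the terms that meet a given block.

* If the block meets $X'$, the sum over $X$ and each sum over a $Y_i$ give a factor $C\varepsilon$. The total is $O(\varepsilon^2)$.
* If it meets one of the $Y_i$, say $Y_1$, the sum over the $X$ with $U_X\cap Y_1\neq\emptyset$ gives $C\varepsilon|Y_1|_R$. The other $Y_i$, the choice of index and the sum over $n$ give a bounded factor. The second bound in (C3) yields a total $O(\varepsilon^2/\theta)$.

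So (C2) defines an analytic map from the ball $\mathcal N\le\varepsilon$ into the ball $\mathcal N\le C\varepsilon^2/\theta\le\varepsilon/10$. By Cauchy's estimate it is a contraction on the ball $\mathcal N\le\varepsilon/2$. Its fixed point is a uniform limit of iterates, so it is analytic in $W$ and real for real $W$. Moreover $\|\mathcal Q\|_{R,\kappa-\theta}\le\mathcal N(\Gamma)\le C\varepsilon^2/\theta$.

**The field.** Put $V_t=\sum_i[(1-t)f_i+tf_i']$, and let $\nu_t$ be the normalized average with weight $e^{W_t+V_t}$. The $t$-derivative of $\ln\langle e^{W_t+V_t}\rangle_N$ is $\nu_t(\dot W_t)+\nu_t(\dot V_t)$.

Resampling $U_X$ or $B_{R/8}(i)$ gives $|\Delta W_t|\le C\varepsilon$ and $|\Delta V_t|\le CR^2\phi\le C\varepsilon$. Applying (C1) with $V=W_t+V_t$, we find

$$|\nu_t(\dot W_t)|\le CR^2\phi\sum_X\|W_X\|\le C\varepsilon\phi N^2,\qquad|\nu_t(f_i'-f_i)|\le C\varepsilon\phi .$$

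Summing over $i$ and integrating over $t$ gives (11). ∎
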